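\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\WF}{\mathrm{WF}_a}
\newcommand{\Ima}{\mathrm{Im}\,}
\newcommand{\Rea}{\mathrm{Re}\,}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\title{Tunneling along a closed curve and Treves' conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a sum of squares of polynomial vector fields on $\R^7$ which is analytic hypoelliptic in every open set, although its characteristic manifold contains a curve that is symplectically orthogonal to it. This disproves a conjecture of Treves from 1978, as well as the necessity half of his later conjecture on Poisson strata.

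The curve is a circle inside one cotangent fibre. For a companion operator on $\R^5$ we bound the tunneling along this circle from below, and obtain a sum of squares which is analytic hypoelliptic but not microlocally so.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{The setting.} Let $X_1,\dots,X_r$ be real vector fields with analytic coefficients on $\Omega\subset\R^n$, satisfying H\"ormander's bracket condition. The operator $P=-\sum X_j^2$ is then $C^\infty$ hypoelliptic \cite{Ho67}. It is called \emph{analytic hypoelliptic} if, for every open $\Omega'\subset\Omega$ and every $u\in\mathcal D'(\Omega')$, the analyticity of $Pu$ implies that of $u$. This property can fail \cite{BaGo72}.

Let $p_j$ be the symbol of $X_j/i$, let $\Sigma\subset T^*\Omega\setminus0$ be the common zero set of the $p_j$, and let $\sigma$ be the symplectic form. Treves \cite{Tr78} and Tartakoff \cite{Ta80} proved analytic hypoellipticity when $\Sigma$ is a symplectic manifold on which $\sum p_j^2$ vanishes exactly to second order. A \emph{Treves curve} is a non-constant smooth curve in $\Sigma$ whose tangent is everywhere $\sigma$-orthogonal to $T\Sigma$. Treves made two conjectures in the converse direction.
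\begin{itemize}
\item[(A)] \cite{Tr78} If $\Sigma$ is an analytic manifold containing a Treves curve, then $P$ is not analytic hypoelliptic.
\item[(B)] \cite{Tr99} $P$ is analytic hypoelliptic if and only if every Poisson stratum of $\Sigma$ is symplectic.
\end{itemize}
The Poisson strata are obtained by cutting $\Sigma$ into analytic manifolds, then along the loci where the rank of $\sigma$ drops, and then according to the length of the shortest non-vanishing iterated bracket of the $p_j$.

Conjecture (A) has been confirmed for many classes of operators, see for instance \cite{Me80,Ch91}. The ``if'' part of (B) was disproved by Albano, Bove and Mughetti \cite{ABM18}, who record the ``only if'' part as open. See \cite{BoMu20} for a survey and \cite{BoMu26} for recent work in two variables.

The results closest to ours concern closed Treves curves. Operators with such curves can be globally analytic hypoelliptic on a torus \cite{CoHi98}. Hanges \cite{Ha04} found one which is analytic hypoelliptic in the weaker sense of germs at a point, see also \cite{BDT06}. These examples do not contradict (A) or (B). Their curves project to non-constant curves in the base, and an open set which contains only part of such a curve can carry singular solutions.

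In this paper we disprove (A) and the ``only if'' part of (B), by placing a closed Treves curve inside a single cotangent fibre. The plan resembles that of the study of tunneling for $\overline\partial$ by Sj\"ostrand and Vogel \cite{SjVo23}. They take a translation invariant model in which the zero set of the Poisson bracket is explicit, and decompose it into Fourier modes, which are Witten differentials. Near the degenerate set they use a dilation, and a $C^{1,1}$ exponential weight that makes the real part of the operator positive. Our models are of a similar kind, and we use analogous tools in phase space.

\medskip
\textbf{The model.} On $\R^7=\R^4_x\times\R^2_y\times\R_t$, with dual variables $(\xi,\eta,\tau)$, let $P=-\sum_1^8X_j^2$, where $X_j=\partial_{x_j}$ for $1\le j\le4$ and
\begin{equation}\label{P}
\begin{split}
X_5&=x_3\partial_t-x_1\partial_{y_1}+x_2\partial_{y_2},\\
X_6&=x_4\partial_t-x_2\partial_{y_1}-x_1\partial_{y_2},\\
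X_7&=(x_1-x_2)\partial_t-x_3\partial_{y_1}-x_4\partial_{y_2},\\
X_8&=(x_2+x_1^3+x_1|y|^2)\partial_t+(y_2-x_4)\partial_{y_1}+(x_3-y_1)\partial_{y_2}.
\end{split}
\end{equation}
These fields are divergence free. The bracket condition holds because $[X_3,X_5]=\partial_t$, $[X_1,X_5]=-\partial_{y_1}$ and $[X_2,X_5]=\partial_{y_2}$.

For $\tau\ne0$ put $\nu=\eta/\tau$, $\mu=1-\nu_1^2-\nu_2^2$ and $y\wedge\nu=y_1\nu_2-y_2\nu_1$. Then
\begin{equation}\label{red}
\begin{split}
p_5/\tau&=x_3-\nu_1x_1+\nu_2x_2,\\
p_6/\tau&=x_4-\nu_2x_1-\nu_1x_2,\\
(p_7+\nu_1p_5+\nu_2p_6)/\tau&=\mu x_1-x_2,\\
(p_8+\nu_1p_6-\nu_2p_5)/\tau&=\mu x_2+x_1^3+(y_1^2+y_2^2)x_1-y\wedge\nu .
\end{split}
\end{equation}
Hence, for $\tau\neq0$, both $\Sigma$ and its complexification $\Sigma^\C$ are given by
\begin{equation}\label{Sigma}
\xi=0,\qquad x=x_1e(\nu),\qquad x_1^3+(\mu^2+y_1^2+y_2^2)x_1=y\wedge\nu,
\end{equation}
where $e(\nu)=(1,\mu,\nu_1-\mu\nu_2,\nu_2+\mu\nu_1)$.

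The matrix $(\{p_j,p_k\})_{1\le j,k\le8}$ has a vanishing upper left $4\times4$ block. Its determinant is therefore the square of
\begin{equation}\label{det}
\det(\partial_{x_k}p_{4+j})_{1\le j,k\le4}=(\tau^2-|\eta|^2)^2+\tau^4(3x_1^2+|y|^2).
\end{equation}
Here we used \eqref{red} for $\tau\ne0$, and continuity at $\tau=0$. On $\Sigma$ this determinant vanishes exactly on
\begin{equation}\label{S}
S=\{x=\xi=0,\ y=0,\ |\eta|=|\tau|\ne0\}.
\end{equation}
So, away from $S$, the $dp_j$ are independent on $\Sigma$ and $\Sigma$ is symplectic. At a point of $S$ we see from \eqref{red} that the $dp_j$ span the same space as the eight independent forms
\[
d\xi_1,\dots,d\xi_4,\quad dx_2,\quad dx_3-\nu_1dx_1,\quad dx_4-\nu_2dx_1,\quad \nu_2dy_1-\nu_1dy_2 .
\]
Thus $\Sigma$ is everywhere an analytic manifold of codimension $8$, on which $\sum p_j^2$ vanishes exactly to second order.

Consider the circle $\gamma\subset S$, lying in the fibre over the origin,
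\begin{equation}\label{gamma}
\gamma(\theta):\quad (x,y,t)=0,\quad \xi=0,\quad \eta=(\cos\theta,\sin\theta),\quad\tau=1 .
\end{equation}
We have $\sigma(\gamma',\cdot)=\pm(\nu_2dy_1-\nu_1dy_2)$, which vanishes on $T\Sigma$. Hence \emph{$\gamma$ is a Treves curve}. Moreover $S$ is the set where the rank of $\sigma|_\Sigma$ drops, so it is a union of Poisson strata. Since $\dim S=3$, \emph{one of these strata is not symplectic}.

\medskip
Our second model lives on $\R^5=\R^2_x\times\R^2_y\times\R_t$. Let $Q=-\sum_1^{10}X_j^2$, where now $X_1=\partial_{x_1}$, $X_2=\partial_{x_2}$,
\[
X_3=x_1(\partial_t+\partial_{y_1})+x_2\partial_{y_2},\qquad X_4=x_2(\partial_t-\partial_{y_1})+x_1\partial_{y_2},
\]
and $X_5,\dots,X_{10}$ are the fields $x_jy_k\partial_t$ and $x_j|x|^2\partial_t$, $j,k\in\{1,2\}$. The bracket condition holds again, and $[X_1,X_3]+[X_2,X_4]=2\partial_t$. The symbol of $Q$ is
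\begin{equation}\label{Q}
\begin{gathered}
|\xi|^2+|\nabla_xf|^2+\tau^2|x|^2(|y|^2+|x|^4),\\
f=\tfrac12(\tau+\eta_1)x_1^2+\tfrac12(\tau-\eta_1)x_2^2+\eta_2x_1x_2 .
\end{gathered}
\end{equation}
The Hessian of $f$ has the eigenvalues $\tau\pm|\eta|$. It follows that the characteristic set is the symplectic manifold $\{x=\xi=0\}$. The symbol vanishes there exactly to second order, except on the set $S$ given by \eqref{S}. We use the notation $S$ and $\gamma$ for both models.

\section{The main results}

\begin{thm}\label{thm1}
The operator $P$ defined by \eqref{P} is analytic hypoelliptic on $\R^7$. Conjecture (A) and the ``only if'' part of conjecture (B) are false in every dimension $n\ge7$, even for operators of step two with exactly double characteristics.
\end{thm}

The next result shows that this kind of regularity need not be microlocal. We write $\WF$ for the analytic wave front set.

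\begin{thm}\label{thm2}
The operator $Q$ is analytic hypoelliptic on $\R^5$. However, there is a tempered distribution $u$ with $\gamma(0)\in\WF(u)\setminus\WF(Qu)$.
\end{thm}

The picture behind both theorems is that tunneling along $\gamma$ costs nothing on the exponential scale, so a singularity can pass from one point of $\gamma$ to another. But $\gamma$ neither leaves its fibre nor goes to higher frequencies. If the right hand side is analytic near the base point, there is no source for such a singularity.

In Section \ref{sec3} we reduce analytic hypoellipticity to the existence of certain weights. They are constructed in Section \ref{sec4}. The tunneling estimate for $Q$ is proved in Section \ref{sec5}.

\subsection{Remaining questions}
We do not settle the microlocal form of the conjectures, which asserts that \emph{microlocal} analytic hypoellipticity fails on a non-symplectic stratum. In view of Theorem \ref{thm2} we expect it to fail for $P$ along $\gamma$, but we have not proved this. Our examples say nothing about (A) in dimension less than $7$.

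\subsection{Notation}
A point of phase space is written $\rho=(w,\omega)$, with $w=(x,y,t)$ and $\omega=(\xi,\eta,\tau)$. We put $\vec p=(p_1,\dots,p_r)$ and $D=\partial/i$, and $H_g$ is the Hamilton field of $g$. The Lipschitz norm includes the supremum norm. Unless an index says otherwise, constants are independent of the small parameters $h$ and $\eps$.

\section{A priori estimates in weighted spaces}\label{sec3}

\subsection{The FBI transform}
We refer to \cite{Sj82,Ma02} for the following facts. Put
\[
Tu(z)=\int \e^{-(z-w)^2/2h}u(w)\,dw,\qquad \Phi_0(z)=\tfrac12|\Ima z|^2,\qquad z\in\C^n .
\]
Let $z(\rho)=w-i\omega$ for $\rho\in\C^{2n}$. We use this map to identify the real phase space with $\C^n$. For $u\in\mathcal S'$ and $\omega\neq0$, we have $\rho\notin\WF(u)$ if and only if $\e^{-\Phi_0/h}Tu=\mO(\e^{-1/Ch})$ uniformly near $\rho$. By the mean value inequality, an $L^2$ bound suffices. The transform $T$ turns $hD_w$ into $hD_z$, and multiplication by $w$ into $z+ihD_z$.

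We use the theorem of Treves and Tartakoff in its microlocal form, which is contained in \cite{Me81}, see also \cite{Sj83}.

\begin{thm}\label{TT}
Let $R=-\sum X_j^2$ with real, analytic, divergence free vector fields. Suppose that $\rho\notin\Sigma$, or that near $\rho$ the set $\Sigma$ is a symplectic analytic manifold on which $\sum p_j^2$ vanishes exactly to second order. Then $\rho\in\WF(u)$ implies $\rho\in\WF(Ru)$.
\end{thm}

For both models this applies at every point outside $S$.

To a real $C^{1,1}$ function $\psi$ we associate
\[
\Phi=\Phi_0-\psi,\qquad \zeta(z)=\tfrac2i\partial_z\Phi,\qquad \iota_\psi(z)=(z+i\zeta(z),\zeta(z))\in\C^{2n}.
\]
In the real coordinates $\rho$ this reads
\begin{equation}\label{iota}
\iota_\psi(\rho)=\rho-\nabla\psi(\rho)-iH_\psi(\rho).
\end{equation}
The use of such complex deformations for sums of squares goes back to Sj\"ostrand and Grigis \cite{Sj83,GrSj85}.

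\subsection{Admissible weights}
Fix $\delta\in\,]0,1/12]$. For $1\le k\le6$ consider the compact convex sets
\[
D_k=\{\rho\in\R^{2n};\ \max(|x|,|\xi|,|y|,|t|,|\tau-1|,|\eta|-2)\le k\delta\},
\]
on which $\tau\ge1/2$. Put $g_0=\delta^2/2-t^2-(\tau-1)^2$. We call a family of real functions $\psi=\psi_\eps$, $0<\eps\ll1$, \emph{admissible} if
\begin{enumerate}
\item[(i)] $\psi=\mO(\eps)$ in $C^{1,1}(D_3)$,
\item[(ii)] $\psi=\eps g_0+\mO(\eps^2)$ on $S\cap D_3$,
\item[(iii)] the vector $a=\vec p\circ\iota_\psi$ satisfies $|\Ima a|\le C\eps|a|$ on $D_2$.
\end{enumerate}

\begin{prop}\label{prop}
Let $R$ be $P$ or $Q$. If there is an admissible family for every small $\delta$, then $R$ is analytic hypoelliptic.
\end{prop}

\begin{proof}
1. Let $Ru$ be analytic in an open set. There $u$ is smooth, and $\WF(u)\subset S$ by Theorem \ref{TT}. So we only have to consider points of the $t$-axis, and by translation invariance only the origin. The fibre of $S$ over the origin consists of the positive multiples of $\pm\gamma$. Since $R$ is real and $\WF(\overline u)=-\WF(u)$, it suffices to show that $\gamma\cap\WF(u)=\emptyset$.

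After a cut-off we may assume that $u\in C_0^\infty$. Choose $\delta$ so small that $Ru$ is analytic near the base projection of $D_3$. Let $L_j$ denote $\frac hiX_j$, and also the corresponding operator on the FBI side. Put
\[
U=Tu,\qquad V_j=L_jU,\qquad F=\sum_jL_jV_j=T(h^2Ru).
\]
By (i), $\e^{-\Phi/h}F=\mO(1)$ on $D_3$ when $\eps$ is small.

Let $K$ be the closure of $D_3\setminus D_1$. On $S\cap K$ we have $\max(|t|,|\tau-1|)\ge\delta$, so $g_0\le-\delta^2/2$. By (i) and (ii), $\psi\le0$ in a neighborhood of $S\cap K$ that does not depend on $\eps$. The functions $\e^{-\Phi_0/h}U$ and $\e^{-\Phi_0/h}V_j$ are bounded everywhere. On the rest of $K$ they are exponentially small, at a rate independent of $\eps$. Hence, for small $\eps$,
\begin{equation}\label{edge}
\e^{-\Phi/h}U,\ \e^{-\Phi/h}V_j=\mO(1)\quad\text{on }K.
\end{equation}

\smallskip
2. Let $\chi$ be smooth, supported in the interior of $D_2$, equal to $1$ on $D_1$, with $0\le\chi\le1$. Put
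\[
(V|W)=\int\chi V\,\overline W\e^{-2\Phi/h}\,d\rho,\qquad\|V\|^2=(V|V).
\]
Let $L$ be one of the $L_j$ or $hD_t$, with symbol $\ell$. Let $b$ have bounded Lipschitz norm, and let $V,W$ be among $U,V_1,\dots,V_r$. We claim that
\begin{equation}\label{qm}
(bLV|W)=(b\,(\ell\circ\iota_\psi)V|W)+\mO(h)(\|V\|+1)(\|W\|+1).
\end{equation}
This is the quantization-multiplication formula of \cite{CoFe78,Sj90}. We include the proof since $\psi$ is only $C^{1,1}$.

On the FBI side, $L=\sum c_\beta(z;h)(hD_z)^\beta$ with polynomial coefficients, and $\sum c_\beta(z;0)\zeta^\beta=\ell(z+i\zeta,\zeta)$. If $c$ is Lipschitz with support in $D_2$, and $V'$, $W$ are holomorphic, an integration by parts gives
\[
\int c\,(hD_{z_k}V')\overline W\e^{-2\Phi/h}d\rho=\int(c\,\zeta_k-hD_{z_k}c)V'\,\overline W\e^{-2\Phi/h}d\rho .
\]
Since $c\,\zeta_k$ is again Lipschitz, we can iterate. Each error term is $\mO(h)$ times the product of the weighted $L^2(D_2)$ norms of $W$ and of some $(hD_z)^\beta V$.

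On a ball of radius $\sqrt h$ around $z_0$ we have
\[
\Phi(z)=\Phi(z_0)+\Rea\big(i\zeta(z_0)\cdot(z-z_0)\big)+\mO(h).
\]
Cauchy's inequalities for $V\e^{-i\zeta(z_0)\cdot(z-z_0)/h}$ on these balls bound the weighted $L^2(D_2)$ norm of $(hD_z)^\beta V$ by a constant times the weighted $L^2(D_3)$ norm of $V$. By \eqref{edge} the latter is at most $\|V\|+\mO(1)$. This proves \eqref{qm}.

\smallskip
3. Put $A=\|U\|+1$ and $B=(\sum\|V_j\|^2)^{1/2}+1$. With $b=\overline a_j$, formula \eqref{qm} gives $(V_j|a_jU)=\|a_jU\|^2+\mO(h)A^2$. Summing over $j$, we get
\begin{equation}\label{aU}
\||a|U\|\le B+C\sqrt hA .
\end{equation}
For both models, $h\cdot hD_t$ is a linear combination of the commutators $[L_j,L_k]$ with constant coefficients. By \eqref{qm} and \eqref{aU},
\[
|(L_jV_k|U)|\le B\||a|U\|+ChAB\le B^2+C\sqrt hAB .
\]
Since $\tau\circ\iota_\psi=\tau+\mO(\eps)$, formula \eqref{qm} also gives $\Rea(hD_tU|U)\ge\frac14\|U\|^2-ChA^2$. Hence $hA^2\le C(B^2+\sqrt hAB+h^2A^2)$, and for small $h$
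\begin{equation}\label{sub}
\sqrt hA\le CB,\qquad \||a|U\|\le CB .
\end{equation}

\smallskip
4. Two more applications of \eqref{qm} give
\[
(L_jV_j|U)=(a_jV_j|U)+\mO(h)AB,\qquad \|V_j\|^2=(\overline a_jV_j|U)+\mO(h)AB .
\]
We subtract, sum over $j$, and use (iii) and \eqref{sub}:
\[
\sum_j\|V_j\|^2\le|(F|U)|+2B\||\Ima a|U\|+ChAB\le CA+C(\eps+\sqrt h)B^2 .
\]
Now fix $\eps$ small enough. For small $h$ we obtain $B^2\le CA\le Ch^{-1/2}B$, and so $A=\mO(h^{-1})$.

By (ii), $\psi\ge\eps\delta^2/4$ near $\gamma$, where $\chi=1$. Thus $\e^{-\Phi_0/h}U$ is exponentially small in $L^2$ near $\gamma$, and $\gamma\cap\WF(u)=\emptyset$.
\end{proof}

\section{Construction of the weights}\label{sec4}

\subsection{A dilation argument}
Let $\alpha=0$ for $P$ and $\alpha=1/2$ for $Q$. Put
\[
\widetilde t=t+\frac{y\cdot\eta+\alpha\,x\cdot\xi}{\tau},\qquad g=\frac{\delta^2}2-\widetilde t^{\,2}-(\tau-1)^2,\qquad\kappa_\eps=\exp(-i\eps H_g).
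\]
Then $g=g_0$ on $S$. Since $g$ is analytic near $D_6$, the complex canonical transformation $\kappa_\eps$ is defined there for small $\eps$.

The function $\tau\widetilde t$ generates the dilations
\begin{equation}\label{dil}
(x,y,t;\xi,\eta,\tau)\mapsto(\e^{\alpha s}x,\e^sy,\e^st;\e^{-\alpha s}\xi,\e^{-s}\eta,\e^{-s}\tau).
\end{equation}
An analytic function which is independent of $t$ and invariant under \eqref{dil} Poisson commutes with $\tau$ and $\widetilde t$. It is therefore preserved by $\kappa_\eps$. Define $s=s_\eps(\rho)$ by $\tau\circ\kappa_\eps=\e^{-s}\tau$. This function is complex valued and $\mO(\eps)$ in $C^1(D_6)$.

\begin{lem}\label{IR}
There is a real function $\psi'=\eps g+\mO(\eps^2)$ in $C^2(D_5)$ such that
\[
\iota_{\psi'}\big(z(\kappa_\eps(\rho))\big)=\kappa_\eps(\rho),\qquad\rho\in D_4.
\]
When $\alpha=0$, it does not depend on $(x,\xi)$.
\end{lem}

\begin{proof}
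The map $z\circ\kappa_\eps$ is $\mO(\eps)$-close to the identity in $C^2$. So over $D_5$ the manifold $\kappa_\eps(D_6)$ is a graph $\omega=\zeta(z)$. The form $\sigma=d\omega\wedge dz$ is real on it, because $\kappa_\eps$ is canonical. Thus $\Ima(\zeta\cdot dz)$ is closed, and it equals $-d\Phi'$ for a real function $\Phi'$ on the convex set $D_5$. This means that $\zeta=\frac2i\partial_z\Phi'$.

Put $\psi'=\Phi_0-\Phi'$. Taking imaginary parts in \eqref{iota}, we get $H_{\psi'}=\eps H_g+\mO(\eps^2)$ in $C^1$. It remains to adjust the additive constant. When $\alpha=0$, the map $\kappa_\eps$ fixes $(x,\xi)$ and acts only on the other variables, which gives the last statement.
\end{proof}

\subsection{The homogeneous case}
For $Q$, the functions $\tau^{-1/2}p_j$, $j\le4$, and $\tau^{1/2}p_j$, $j\geq5$, are independent of $t$ and invariant under \eqref{dil}. Hence
\[
p_j\circ\kappa_\eps=\e^{\mp s/2}p_j=(1+\mO(\eps))p_j .
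\]
Since $p_j$ is real on $D_4$, the family $\psi'$ satisfies (iii). Conditions (i) and (ii) follow from Lemma \ref{IR}. By Proposition \ref{prop}, $Q$ is analytic hypoelliptic.

\subsection{The degenerate case}
The manifold \eqref{Sigma} is not invariant under \eqref{dil}. Indeed, $\kappa_\eps$ preserves $x$, $\xi$, $\nu$ and $\tau y$, so it replaces $y$ by $\e^sy$. We compensate for this by moving $x$. The cubic in \eqref{Sigma} has a triple root on $S$, and the resulting deformation is only Lipschitz.

\begin{lem}\label{root}
There is a function $R_1(s,q)$, defined for small $s\in\C$ and $q=(x_1,\mu,y)\in\R^4$ and Lipschitz on bounded sets, such that $\lambda=x_1+sR_1(s,q)$ solves
\begin{equation}\label{cubic}
\lambda^3+(\mu^2+\e^{2s}|y|^2)\lambda=\e^s\big(x_1^3+(\mu^2+|y|^2)x_1\big).
\end{equation}
\end{lem}

\begin{proof}
Let $|q|=1$. For $s=0$ we have the root $\lambda=x_1$. There the $\lambda$-derivative of the left hand side is $3x_1^2+\mu^2+|y|^2\ge1$. The implicit function theorem on the compact sphere gives a root $x_1+sR_1(s,q)$, with $R_1$ analytic for small $s$.

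Equation \eqref{cubic} is homogeneous in $(\lambda,q)$. So we can extend $R_1$ to be positively homogeneous of degree one in $q$, and this extension is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
1. For $\rho\in D_4$ let $\widehat\kappa(\rho)$ be the point obtained from $\kappa_\eps(\rho)$ by replacing its $x$-component with
\[
x+sR_1(s,q)\,e(\nu).
\]
Here $s$, $q$ and $\nu$ are evaluated at $\rho$. Then $\widehat\kappa-\mathrm{id}=\mO(\eps)$ in the Lipschitz norm.

If $\rho\in\Sigma$, the new $x$-component is $\lambda e(\nu)$, and the right hand side of \eqref{cubic} equals $(\e^sy)\wedge\nu$. Comparing with \eqref{Sigma}, we see that
\begin{equation}\label{into}
\widehat\kappa(\Sigma\cap D_4)\subset\Sigma^\C .
\end{equation}
The map $\beta=z\circ\widehat\kappa$ is also $\mO(\eps)$-close to the identity in the Lipschitz norm. It is therefore bi-Lipschitz, and $D_2\subset\beta(D_3)$, $\beta(D_4)\subset D_5$.

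\smallskip
2. Write $z=(z'',z')$ with $z''=x-i\xi$, and let $E=\beta(\Sigma\cap D_4)$. Since $\xi=0$ on $\Sigma$, we have $\Ima z''=\Ima(sR_1e)$ at the point $\beta(\rho)\in E$. So the restriction of $\Ima z''$ to $E$ is $\mO(\eps)$ in the Lipschitz norm.

Let $\varphi=\frac12|\Ima z''|^2$. On $E$ we have $\varphi=\mO(\eps^2)$ and $\nabla\varphi=\mO(\eps)$. For $z_1,z_2\in E$,
\begin{gather*}
|\nabla\varphi(z_1)-\nabla\varphi(z_2)|\le C\eps|z_1-z_2|,\\
|\varphi(z_1)-\varphi(z_2)-\nabla\varphi(z_2)\cdot(z_1-z_2)|=\tfrac12|\Ima(z_1''-z_2'')|^2\le C\eps^2|z_1-z_2|^2 .
\end{gather*}
These are the hypotheses of Whitney's extension theorem in $C^{1,1}$, whose constant depends only on the dimension \cite[Chapter VI, Theorem 4]{St70}. It provides a real function $\psi''=\mO(\eps)$ in $C^{1,1}$ with $\psi''=\varphi$ and $\nabla\psi''=\nabla\varphi$ on $E$. We set
\[
\psi=\psi'+\psi''.
\]
Condition (i) holds. Each point of $S\cap D_3$ lies within $\mO(\eps)$ of $E$, so $\psi''=\mO(\eps^2)$ there. This gives (ii).

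\smallskip
3. We have
\[
\Phi=\Big(\tfrac12|\Ima z'|^2-\psi'(z')\Big)+(\varphi-\psi''),
\]
and the gradient of the second term vanishes on $E$. Let $\rho\in\Sigma\cap D_4$. At $\beta(\rho)$ the component $\zeta''$ is then $0$. So the $(x,\xi)$-components of $\iota_\psi(\beta(\rho))$ are $(z'',0)$, which are those of $\widehat\kappa(\rho)$. The other components agree as well, by Lemma \ref{IR}. Thus $\iota_\psi(\beta(\rho))=\widehat\kappa(\rho)$, and \eqref{into} shows that
\[
a\circ\beta=0\quad\text{on }\Sigma\cap D_4 .
\]
By \eqref{iota}, $\iota_\psi\circ\beta-\mathrm{id}=\mO(\eps)$ in the Lipschitz norm on $D_4$. The same is then true of $a\circ\beta-\vec p$, and this function vanishes on $\Sigma\cap D_4$. As the $dp_j$ are independent on $\Sigma$, we get for $\rho\in D_3$
\[
|a(\beta(\rho))-\vec p(\rho)|\le C\eps\,\mathrm{dist}(\rho,\Sigma\cap D_4)\le C\eps|\vec p(\rho)| .
\]
Since $\vec p(\rho)$ is real and $D_2\subset\beta(D_3)$, condition (iii) follows. By Proposition \ref{prop}, $P$ is analytic hypoelliptic.

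\smallskip
4. For $n>7$ we add variables $x_k$, $5\le k\le n-3$, and the fields $\partial_{x_k}$, $x_k\partial_t$, $x_k\partial_{y_1}$, $x_k\partial_{y_2}$. This only adds the equations $x_k=\xi_k=0$ to those of $\Sigma$. The symbol still vanishes exactly to second order, $\Sigma$ is symplectic precisely outside $S$, and $\gamma$ is a Treves curve. The proof above applies with the new components of $e(\nu)$ set equal to $0$.
\end{proof}

\section{Witten Laplacians and tunneling}\label{sec5}

It remains to prove the second assertion of Theorem \ref{thm2}. We take the Fourier transform in $(y,t)$, with $\tau>0$, and put $\eta=\tau\nu$. Identifying $x$ and $\nu$ with complex numbers, we have $|\nabla_xf|=\tau|x+\nu\overline x|$. By \eqref{Q}, the operator $Q$ becomes
\[
Q_\tau=-\Delta_x-|x|^2\Delta_\nu+\tau^2V,\qquad V=|x+\nu\overline x|^2+|x|^6 .
\]
Since $\Delta_xf=2\tau$, we can write
\[
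Q_\tau=\Box_f^{(0)}+2\tau+|x|^2(-\Delta_\nu+\tau^2|x|^4),
\]
where $\Box_f^{(0)}=-\Delta_x+|\nabla_xf|^2-\Delta_xf\ge0$ is the Witten Laplacian of $f$. Hence the Friedrichs extension of $Q_\tau$ on $L^2(\R^4)$ is $\ge2\tau$. Its inverse preserves positivity, because the quadratic form does not increase under $W\mapsto|W|$.

Let $0\le G\in C_0^\infty(\R^4)$ be supported in $\{\nu_1<0\}$ and equal to $1$ near $x=0$, $\nu=-1$. Put $W_\tau=Q_\tau^{-1}G\ge0$. This function is smooth where $x\ne0$.

For small $\eps>0$ consider the arc
\[
\Gamma:\quad x=\eps\e^{i\theta},\quad\nu=-\e^{2i\theta},\qquad0\le\theta\le\pi/2,
\]
which runs from $\nu=-1$ to $\nu=1$. On it $V=\eps^6$. Its length in the Lithner--Agmon metric $V(dx^2+|x|^{-2}d\nu^2)$ is therefore $\mO(\eps^2)$. We turn this into a lower bound by a standard chain of barriers.

We measure distances in the coordinates $m=(x,\nu/\eps)\in\R^4$, and put $r=1/(\tau\eps^3)$.

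\begin{lem}\label{tunnel}
There is an absolute constant $C$ such that, for $\eps$ small and $\tau\ge\tau(\eps)$,
\[
W_\tau\ge C^{-1}r^2\e^{-C\eps^2\tau}
\]
on the ball of radius $r$ around the end point $x=i\eps$, $\nu=1$ of $\Gamma$.
\end{lem}

\begin{proof}
In the coordinates $m$ we have $Q_\tau=-\sum A_{jj}\partial_j^2+\tau^2V$ with $A=\mathrm{diag}(1,1,b,b)$ and $b=|x|^2/\eps^2$. For large $\tau$, within distance $3r$ of $\Gamma$,
\[
1/2\le b\le2,\qquad 0\le\tau^2V\le2r^{-2}.
\]

Let $m_0$ be the initial point of $\Gamma$. On $B(m_0,2r)$ the function $\phi=(4r^2-|m-m_0|^2)/20$ satisfies $Q_\tau\phi\le(12+8)/20=G$. The maximum principle gives $W_\tau\ge3r^2/20$ on $B(m_0,r)$.

Next let $m_1\in\Gamma$ and suppose that $W_\tau\ge c$ on $B(m_1,r)$. Put $\varrho=|m-m_1|/r$ and $\phi=\e^{-7\varrho^2}-\e^{-63}$. For $1\le\varrho\le3$ we have $0\le\phi\le1$ and
\[
Q_\tau\phi\le r^{-2}(-98+84+2)\e^{-7\varrho^2}<0\le Q_\tau W_\tau .
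\]
The maximum principle on this annulus gives $W_\tau\ge c\phi$. So $W_\tau\ge c_0c$ on $B(m_1,2r)$, where $c_0=\e^{-28}-\e^{-63}$. This allows us to move the centre of the ball by $r$ along $\Gamma$.

The length of $\Gamma$ in these coordinates is at most $5/\eps$. We reach its end after at most $5\eps^2\tau+1$ steps, which proves the lemma.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm2}]
Put
\[
u(x,y,t)=\sum_{\tau=1}^\infty\tau^{-2}\e^{it\tau}\int\e^{iy\cdot\eta}\,W_\tau(x,\eta/\tau)\,d\eta .
\]
Then $Qu$ is given by the same formula with $G$ in place of $W_\tau$. Both series converge in $L^2(\R^4\times(\R/2\pi\mathbb Z))$, so they define tempered distributions on $\R^5$.

The $(y,t)$-spectrum of $Qu$ lies in $\{\eta_1\le0\}$, whereas $\eta=(1,0)$ at $\gamma(0)$. Hence $\e^{-\Phi_0/h}T(Qu)$ is exponentially small near $\gamma(0)$, and $\gamma(0)\notin\WF(Qu)$.

On the other hand, the value of $\e^{-\Phi_0/h}Tu$ at $\gamma(0)$ is
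\[
(2\pi h)^{3/2}\sum_{\tau\geq1}\tau^{-2}\iint\e^{-(|x|^2+|h\eta-(1,0)|^2+(h\tau-1)^2)/2h}\,W_\tau(x,\eta/\tau)\,dx\,d\eta .
\]
All terms are non-negative. Let $1/h$ be a large integer. We keep only the term $\tau=1/h$, and integrate only over the ball of Lemma \ref{tunnel}. On this ball $|x|\le2\eps$ and $h\eta-(1,0)=\mO_\eps(h)$. We obtain the lower bound
\[
c_\eps h^N\e^{-(C+2)\eps^2/h},
\]
with $c_\eps>0$ and a fixed $N$. Since $\eps$ is arbitrary, $\e^{-\Phi_0/h}Tu$ is not exponentially small at $\gamma(0)$. Thus $\gamma(0)\in\WF(u)$.
\end{proof}

\end{document}
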